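\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{claim}[definition]{Claim}
\newtheorem{problem}[definition]{Problem}
\newtheorem{fact}[definition]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{\bf\Large Strong coloring with $(2+o(1))\Delta$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Strong Coloring Conjecture asserts that a graph of maximum degree $\Delta$ stays $2\Delta$-colorable when vertex-disjoint cliques of size $2\Delta$ are added to it. We prove that $(2+o(1))\Delta$ colors suffice, whatever the number of vertices, improving Haxell's bound $(11/4+o(1))\Delta$. For graphs with at most $\exp(\Delta^{1-\varepsilon})$ vertices, we also allow the cliques to be as large as the number of colors. The same method shows that $r$-uniform multihypergraphs have chromatic index at most $(r-1+1/r+o(1))\Delta$.
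\end{abstract}

\section{Introduction}\label{SEC:Intro}
A \textbf{partitioned graph} is a pair $(G,\cP)$, where $G$ is a finite graph and $\cP$ is a partition of $V(G)$ into nonempty sets, called \textbf{blocks}. We write $G_{\cP}$ for the graph obtained from $G$ by turning every block into a clique. An independent set of $G_{\cP}$ is a \textbf{partial independent transversal}, and it is an \textbf{independent transversal} if it meets every block. For a real number $k\ge 1$, we call $(G,\cP)$ \textbf{$k$-bounded} if every block has at most $k$ vertices and the maximum degree of $G$ satisfies $\Delta(G)\le k/2$.

An $n$-vertex graph $G$ is \textbf{strongly $k$-colorable} if, after $k\lceil n/k\rceil-n$ isolated vertices are added, every partition $\cP$ into blocks of size $k$ satisfies $\chi(G_{\cP})=k$. The least such $k$ is the \textbf{strong chromatic number} $s\chi(G)$. Strong coloring is a tiling problem: with $m$ blocks of size $k$, a proper $k$-coloring of $G_{\cP}$ is a perfect $K_m$-tiling of its complement.

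Strong colorings were introduced independently by Alon~\cite{Alo88} and Fellows~\cite{Fel90}, and Alon~\cite{Alo92} proved that $s\chi(G)=O(\Delta)$, where $\Delta=\Delta(G)$. Haxell obtained the bound $3\Delta-1$ in~\cite{Hax04} and lowered it to $(11/4+o(1))\Delta$ in~\cite{Hax08}. As far as we know, this is still the best general bound. In the other direction, placing the two sides of $K_{\Delta,\Delta}$ in two blocks creates a clique on $2\Delta$ vertices. The Strong Coloring Conjecture says that no example is worse.

\begin{conjecture}[see Aharoni--Berger--Ziv~\cite{ABZ07}]\label{CONJ:strong}
Let $k\ge1$ be an integer. Suppose that $(G,\cP)$ is $k$-bounded. Then $\chi(G_{\cP})\le k$.
\end{conjecture}

Two relaxations are known: Haxell~\cite{Hax01} found a single color class, and Aharoni--Berger--Ziv~\cite{ABZ07} proved the fractional version. The bound $s\chi(G)\le2\Delta$ was established for $\Delta\ge n/6$ by Axenovich--Martin~\cite{AM06} and Johansson--Johansson--Markstr\"om~\cite{JJM10}. Independent transversals and their packings have also been studied under other degree conditions (see e.g.~\cite{LS07,CT24,Zha26}). The earlier result closest to ours is the following.

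\begin{theorem}[Lo--Sanhueza-Matamala~\cite{LSM19}]\label{THM:LSM}
Let $\alpha,\varepsilon>0$ and let $n$ be sufficiently large. Suppose that $G$ is an $n$-vertex graph with $\Delta(G)\ge \alpha n$. Then $s\chi(G)\le(2+\varepsilon)\Delta(G)$.
\end{theorem}

Theorem~\ref{THM:LSM} concerns a bounded number of blocks. Our main result has no such restriction, and it confirms Conjecture~\ref{CONJ:strong} up to a factor $1+o(1)$.

\begin{theorem}\label{THM:main}
For every $\varepsilon>0$ there exists $k_0$ such that every $k$-bounded partitioned graph $(G,\cP)$ with $k\ge k_0$ satisfies
\begin{align*}
\chi(G_{\cP})\le(1+\varepsilon)k.
\end{align*}
\end{theorem}

Our second result moves the error from the number of colors to the degree. It extends Theorem~\ref{THM:LSM} from $\Delta\ge \alpha n$ to $\Delta\ge(\log n)^{1+\varepsilon}$.

\begin{theorem}\label{THM:perfect}
For every $\varepsilon\in(0,1/2)$ there exists $k_0$ such that the following holds for all integers $k\ge k_0$. Suppose that $(G,\cP)$ has at most $\exp(k^{1-\varepsilon})$ vertices, that all its blocks have size at most $k$, and that $\Delta(G)\le(1/2-\varepsilon)k$. Then $\chi(G_{\cP})\le k$.
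\end{theorem}

\noindent\textbf{Remarks.}
\begin{itemize}
\item The example $K_{\Delta,\Delta}$ shows that both theorems are asymptotically sharp. In the setting of Theorem~\ref{THM:main}, Haxell's theorem~\cite{Hax08} gives $(11/8+o(1))k$.
\item We do not prove Conjecture~\ref{CONJ:strong} exactly. Also, Theorem~\ref{THM:main} uses slightly more colors than the size of a block, so it does not by itself bound $s\chi(G)$. For graphs too large for Theorem~\ref{THM:perfect}, we do not improve Haxell's bound on $s\chi(G)$.
\end{itemize}

The method also applies to edge colorings. Alon--Kim~\cite{AK97} conjectured that an $r$-uniform hypergraph of maximum degree $\Delta$, in which any two edges share at most $t$ vertices, has chromatic index at most $(t-1+1/t+o(1))\Delta$. The case $t=r$, where repeated edges are allowed, is a hypergraph version of Shannon's Theorem. Its fractional form is due to F\"uredi--Kahn--Seymour~\cite{FKS93}, and to our knowledge the integral form was open for every $r\ge3$.

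\begin{theorem}\label{THM:Shannon}
Let $r\ge2$ and $\varepsilon>0$, and let $\Delta$ be sufficiently large. Then every $r$-uniform multihypergraph of maximum degree at most $\Delta$ has chromatic index at most $(r-1+1/r+\varepsilon)\Delta$.
\end{theorem}

This is sharp whenever a projective plane of order $r-1$ exists, as one sees by repeating each of its lines $\lfloor\Delta/r\rfloor$ times.

Section~\ref{SEC:prelim} collects our tools. Section~\ref{SEC:main} derives Theorems~\ref{THM:main} and~\ref{THM:Shannon} from two propositions, which are proved in Sections~\ref{SEC:even} and~\ref{SEC:local}. Theorem~\ref{THM:perfect} is proved in Section~\ref{SEC:perfect}, and Section~\ref{SEC:Remark} closes with two problems.

\section{Preliminaries}\label{SEC:prelim}
For a function $w$ on a set $V$ and a subset $U\subseteq V$, let $w(U)\coloneqq\sum_{v\in U}w(v)$. Deleting the edges of $G$ inside blocks does not change $G_{\cP}$, so we always assume that blocks are independent in $G$. The next two theorems are needed only in Section~\ref{SEC:perfect}.

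\begin{theorem}[Haxell~\cite{Hax01}]\label{THM:Haxell}
If every block of $(G,\cP)$ has at least $2\Delta(G)$ vertices, then $(G,\cP)$ has an independent transversal.
\end{theorem}

\begin{theorem}[Aharoni--Berger--Ziv~\cite{ABZ07}]\label{THM:ABZ}
Let $d$ be even. If every block of $(G,\cP)$ has exactly $d$ vertices and $\Delta(G)\le d/2$, then there is a random independent transversal that contains each vertex with probability $1/d$.
\end{theorem}

We use the following standard forms of the Local Lemma, McDiarmid's inequality and Chernoff's inequality (see e.g.~\cite{AS16,JLR00}).

\begin{fact}\label{FACT:prob}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $b$ of the others. If $ep(b+1)\le1$, then with positive probability none of them occurs.
\item Suppose that $X$ is a function of $m$ independent random variables, and that changing one of them changes $X$ by at most $b$. Then $\PP[|X-\E X|\ge a]\le2\exp(-2a^2/(mb^2))$ for all $a>0$.
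\item Suppose that $X$ is a sum of independent Bernoulli or hypergeometric variables and has mean $\mu$. Then $\PP[X\le\mu/2]\le e^{-\mu/8}$, and $\PP[X\ge\mu+a]\le\exp(-a^2/(2\mu+a))$ for all $a>0$.
\end{enumerate}
\end{fact}

The next lemma is a form of the classical existence theorem for market equilibria (see Gale~\cite{Gal55}). We include its usual proof.

\begin{lemma}\label{LEMMA:equilibrium}
Let $V$ be a finite nonempty set and let $\alpha>\beta>0$. Suppose that $f\colon(0,\infty)^V\to[0,1]^V$ is continuous and that $\sum_v t_vf_v(t)\ge\alpha\sum_v t_v$ for every $t$. Then some $t$ satisfies $f_v(t)\ge\beta$ for all $v\in V$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:equilibrium}]
Let $\theta\coloneqq(\alpha-\beta)/|V|$. For a probability vector $x$ on $V$, let $g(x)\coloneqq f(x+\theta\mathbf 1)$. Then $\sum_vx_vg_v(x)\ge\alpha-\theta|V|=\beta$. Put $h_v(x)\coloneqq\max\{0,\beta-g_v(x)\}$ and $H(x)\coloneqq\sum_vh_v(x)$. By Brouwer's theorem, the map $x\mapsto(x+h(x))/(1+H(x))$ has a fixed point $x$, and there $h(x)=H(x)x$. If $H(x)>0$, then $g_v(x)<\beta$ whenever $x_v>0$, which contradicts $\sum_vx_vg_v(x)\ge\beta$. So $H(x)=0$, and $t\coloneqq x+\theta\mathbf 1$ is as required.
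\end{proof}

We treat our two coloring problems in a common language. Fix $a_1,\ldots,a_\tau\in(0,1]$. A \textbf{system} consists of a finite graph $\Gamma$ on a set $V$ and, for each $v\in V$, sets $A_1(v),\ldots,A_\tau(v)$ whose union is the closed neighborhood of $v$. It is \textbf{$k$-bounded} if $|A_i(v)|\le a_ik$ for all $i$ and $v$. The \textbf{subsystem} on $U\subseteq V$ has graph $\Gamma[U]$ and sets $A_i(v)\cap U$. A \textbf{class} is a family of systems, all with the same $a_1,\ldots,a_\tau$, that is closed under taking subsystems. We need two classes.
\begin{itemize}
\item For partitioned graphs, $\Gamma\coloneqq G_{\cP}$, the set $A_1(v)$ is the block of $v$, the set $A_2(v)$ is $N_G(v)$, and $(a_1,a_2)\coloneqq(1,1/2)$. The two meanings of $k$-bounded then agree.
\item For $r$-uniform multihypergraphs, $\Gamma$ is the line graph, $A_i(e)$ is the set of edges containing the $i$-th vertex of $e$, and $a_1=\cdots=a_r\coloneqq1$. Here $k$-bounded means maximum degree at most $k$.
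\end{itemize}
Distances are always measured in $\Gamma$. In a $k$-bounded system, a ball of radius $\rho$ has at most $(\tau k)^\rho$ vertices, and greedy coloring gives $\chi(\Gamma)\le\tau k$.

A \textbf{$(d,D,Q)$-input} is a $d$-bounded system with a labeling $V\to[Q]$ in which distinct vertices at distance at most $D$ have distinct labels. Its subsystems are again $(d,D,Q)$-inputs. An input may also carry vertex weights.

A \textbf{local procedure} draws one \textbf{seed} uniformly from a finite set, and an independent private random variable at each vertex. Its output at a vertex $v$ is a measurable function of the seed, and of the input and the private variables within some distance $\rho$ of $v$. Neither the set of seeds nor the \textbf{radius} $\rho$ may depend on the input. Running boundedly many local procedures in succession, each on a locally determined subsystem, gives a local procedure.

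\begin{definition}\label{DEF:good}
Let $c\ge1$. A class is \textbf{$c$-good} if for all integers $d,W\ge1$ there exists $D$ such that, for every $Q$, some local procedure does the following. Given a $(d,D,Q)$-input from the class with weights $w\colon V\to\{0,\ldots,W\}$, it outputs an independent set $I$ of $\Gamma$ with
\begin{align*}
\E\,w(I)\ge\frac{w(V)}{cd}-|V|.
\end{align*}
\end{definition}

\section{Proofs of Theorems~\ref{THM:main} and~\ref{THM:Shannon}}\label{SEC:main}
Our plan resembles the work of Chen--Liu--Sun--Wang~\cite{CLSW25} on tilings with the $H$-shaped tree, which develops a method of Koml\'os~\cite{Kom00} and Grosu--Hladk\'y~\cite{GH12}. Two features of their argument have analogues here. First, they improve a tiling by many disjoint modifications of bounded size, passing through a larger family of auxiliary structures, so that a bounded number of rounds is enough. Second, they obtain an even cover by mixing boundedly many uneven embeddings inside a blowup. For us, the analogue of the first feature is a local procedure. The colors play the role of the blowup, since they are shared equally among the boundedly many seeds.

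The local procedures are provided by the following proposition, which is proved in Section~\ref{SEC:local}.

\begin{proposition}\label{PROP:good}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{PROP:good-1} The class of partitioned graphs is $1$-good.
\item\label{PROP:good-2} For $r\ge2$, the class of $r$-uniform multihypergraphs is $(r-1+1/r)$-good.
\end{enumerate}
\end{proposition}

Definition~\ref{DEF:good} controls only a total weight, whereas a coloring needs control at every vertex. The next proposition, proved in Section~\ref{SEC:even}, bridges this gap by choosing the weights as a fixed point.

\begin{proposition}\label{PROP:even}
For every $c$-good class and every $\varepsilon\in(0,1)$ there is an integer $C$ with the following property. For each $k$-bounded system in the class with $k\ge C$, there are independent random variables $(\xi_v)_{v\in V}$ and random independent sets $I_1,\ldots,I_R$ of $\Gamma$, where $R\le C$, such that
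\begin{enumerate}[label=(\roman*)]
\item\label{even-1} the event $v\in I_j$ is determined by the variables $\xi_u$ with $u$ within distance $C$ of $v$;
\item\label{even-2} $\PP[u,v\in I_j]\le C^2/k^2$ for all $j$ and all distinct $u,v\in V$;
\item\label{even-3} $\frac1R\sum_{j=1}^R\PP[v\in I_j]\ge\frac{1-\varepsilon}{ck}$ for every $v\in V$.
\end{enumerate}
\end{proposition}

From here we proceed as in Kahn's work~\cite{Kah96} on the chromatic index of multigraphs, removing random color classes in small batches.

\begin{corollary}\label{CORO:bite}
Fix a $c$-good class and $\varepsilon\in(0,1/6)$, and let $k$ be sufficiently large. Then every $k$-bounded system in the class has a family of at most $c\varepsilon k$ independent sets whose removal leaves a $(1-\varepsilon+3\varepsilon^2)k$-bounded subsystem.
\end{corollary}
\begin{proof}[Proof of Corollary~\ref{CORO:bite}]
Take $I_1,\ldots,I_R$ from Proposition~\ref{PROP:even} and let $m\coloneqq R\lfloor c\varepsilon k/R\rfloor$. Let $J_1,\ldots,J_m$ consist of $m/R$ copies of each $I_j$, each generated by its own independent copy of $(\xi_v)_{v\in V}$.

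Fix a set $A=A_i(v)$. Let $J_j'\coloneqq J_j\cap A$ if this set has at most $k^{1/4}+1$ elements, and let $J_j'\coloneqq\emptyset$ otherwise. For $u\in A$, Markov's inequality and property~\ref{even-2} give
\begin{align*}
\PP[u\in J_j\setminus J_j']\le k^{-1/4}\sum_{u'\in A\setminus\{u\}}\PP[u,u'\in J_j]\le C^2k^{-5/4}.
\end{align*}
Hence $\sum_j\PP[u\in J_j']\ge\varepsilon-\varepsilon^2-o(1)$ by property~\ref{even-3}. So the variable $X\coloneqq|A\setminus\bigcup_jJ_j'|$ satisfies
\begin{align*}
\E X\le|A|\exp\left(-\varepsilon+\varepsilon^2+o(1)\right)\le(1-\varepsilon+2\varepsilon^2)a_ik.
\end{align*}
Changing one $J_j$ changes $X$ by at most $k^{1/4}+1$. By McDiarmid's inequality, the event $X>(1-\varepsilon+3\varepsilon^2)a_ik$ has probability $\exp(-\Omega(\sqrt k))$.

By property~\ref{even-1}, this event is determined by the variables within distance $C+1$ of $v$. It is therefore mutually independent of all but at most $\tau(\tau k)^{2C+2}$ of the corresponding events for other pairs $(i,v)$. By the Local Lemma, there is an outcome in which none of these events occurs.
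\end{proof}

\begin{proof}[Proof of Theorems~\ref{THM:main} and~\ref{THM:Shannon}]
By Proposition~\ref{PROP:good}, it is enough to show that $k$-bounded systems in a $c$-good class satisfy $\chi(\Gamma)\le(c+o(1))k$. Fix $\varepsilon\in(0,1/6)$, let $k$ be large, and put $k_i\coloneqq(1-\varepsilon+3\varepsilon^2)^ik$. Apply Corollary~\ref{CORO:bite} with $k_0,k_1,\ldots$ for as long as $k_i>\varepsilon k$, giving each removed independent set a new color. The remaining subsystem is $\varepsilon k$-bounded, and we color it greedily. Thus
\begin{align*}
\chi(\Gamma)\le\sum_{i\ge0}c\varepsilon k_i+\tau\varepsilon k=\left(\frac{c}{1-3\varepsilon}+\tau\varepsilon\right)k.
\end{align*}
Both theorems follow, since $\varepsilon$ can be arbitrarily small.
\end{proof}

\section{Proof of Proposition~\ref{PROP:even}}\label{SEC:even}
Fix a $c$-good class. The weights supplied by Lemma~\ref{LEMMA:equilibrium} may have ratios that grow with $|V|$, so we first extend Definition~\ref{DEF:good} to arbitrary weights. We separate the scales by a shifting device known from matching algorithms (see e.g.~\cite{GP13}).

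\begin{lemma}\label{LEMMA:real}
For every integer $d\ge1$ and every $\gamma\in(0,1)$ there exists $D$ such that, for every $Q$, some local procedure does the following. Given a $(d,D,Q)$-input from the class with weights $w\colon V\to(0,\infty)$, it outputs an independent set $I$ with $\E\,w(I)\ge(1-\gamma)w(V)/(cd)$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:real}]
Let $K\coloneqq\lceil3/\gamma\rceil$ and $\Lambda\coloneqq\lceil2c\tau dK\rceil$, and take $D$ and a procedure from Definition~\ref{DEF:good} with $W\coloneqq\Lambda^K$. Put $h(v)\coloneqq\lfloor\log_\Lambda w(v)\rfloor$. As part of the seed, choose a uniform residue $b$ modulo $K$. For every integer $j\equiv b\pmod K$, define the \textbf{band}
\begin{align*}
V_j\coloneqq\{v\in V\colon j<h(v)<j+K\}.
\end{align*}
The bands are disjoint, and each vertex lies in one of them with probability $1-1/K$.

Run the procedure on each $V_j$ with the integer weights $\lfloor w(v)/\Lambda^j\rfloor\le W$, using one common seed that is independent of $b$. Call the output $J_j$. Every $v\in V_j$ has $w(v)\ge\Lambda^{j+1}$. So, conditionally on $b$,
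\begin{align*}
\E\,w(J_j)\ge\frac{w(V_j)}{cd}-2\Lambda^j|V_j|\ge\left(\frac1{cd}-\frac2\Lambda\right)w(V_j)\ge\left(1-\frac1K\right)\frac{w(V_j)}{cd}.
\end{align*}
Let $J\coloneqq\bigcup_jJ_j$, and obtain $I$ from $J$ by deleting every vertex that has a neighbor in $J$ from a higher band. Then $I$ is independent. If $u$ lies in a higher band than $v$, then $h(u)\ge h(v)+2$ and so $w(v)<w(u)/\Lambda$. The deleted weight is therefore at most $\tau d\,w(J)/\Lambda\le w(J)/K$. Altogether, $\E\,w(I)\ge(1-1/K)^3w(V)/(cd)$, and every step is local.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:even}]
Let $\gamma\coloneqq\varepsilon/4$, and let $d$ be large in terms of $\gamma,a_1,\ldots,a_\tau$. Take $D$ from Lemma~\ref{LEMMA:real} and put $Q\coloneqq\lceil2(\tau d)^D/\gamma\rceil$. Let the resulting procedure have seed set $[R]$ and radius $\rho$. We show that $C\coloneqq d+R+\rho+D+1$ works.

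Consider a $k$-bounded system with $k\ge C$. At each vertex $v$, make the following independent choices, which together form $\xi_v$. Declare $v$ \textbf{active} with probability $p\coloneqq(1-\gamma)d/k$. Give it a uniform label from $[Q]$, a uniform number $\theta_v\in[1-\gamma,1]$, and a private variable for the procedure.

Let $S_1$ be the set of active vertices $v$ such that each $A_i(v)$ contains at most $a_id$ active vertices. The number of active vertices in $A_i(v)\setminus\{v\}$ is binomial with mean at most $(1-\gamma)a_id$. As $d$ is large, Chebyshev's inequality gives $\PP[v\in S_1]\ge(1-\gamma/2)p$.

The subsystem on $S_1$ is $d$-bounded. Let $S$ consist of those $v\in S_1$ whose label appears on no other vertex within distance $D$ of $v$ in $\Gamma[S_1]$. Then the subsystem on $S$ is a $(d,D,Q)$-input. By the choice of $Q$,
\begin{align}\label{equ:sample}
\PP[v\in S]\ge(1-\gamma)p\quad\text{for every }v\in V.
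\end{align}

For $t\in(0,\infty)^V$ and $j\in[R]$, let $I_j(t)$ be the output of the procedure on $S$ with seed $j$ and weights $w(v)\coloneqq\theta_vt_v$. Define
\begin{align*}
f_v(t)\coloneqq\frac1R\sum_{j=1}^R\PP[v\in I_j(t)].
\end{align*}
The weight $w(v)$ is uniform on $[(1-\gamma)t_v,t_v]$, so the law of $w$ depends continuously on $t$ in total variation distance. Hence $f$ is continuous. By Lemma~\ref{LEMMA:real} and~\eqref{equ:sample},
\begin{align*}
\sum_vt_vf_v(t)\ge\frac1R\sum_{j=1}^R\E\,w(I_j(t))\ge\frac{1-\gamma}{cd}\,\E\,w(S)\ge\frac{(1-\gamma)^4}{ck}\sum_vt_v.
\end{align*}
Since $(1-\gamma)^4>1-\varepsilon$, Lemma~\ref{LEMMA:equilibrium} gives a vector $t$ with $f_v(t)\ge(1-\varepsilon)/(ck)$ for all $v$. Fix this $t$ and put $I_j\coloneqq I_j(t)$, so that~\ref{even-3} holds.

The vector $t$ depends on the whole system, but it is not random. Membership of a vertex in $S$ is determined by the variables within distance $D+1$ of it, and so membership in $I_j$ is determined by those within distance $\rho+D+1$. This gives~\ref{even-1}. Finally,~\ref{even-2} holds because all vertices of $I_j$ are active.
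\end{proof}

\section{Local procedures}\label{SEC:local}
It remains to prove Proposition~\ref{PROP:good}. In the first two subsections, neighbors are taken in $G$, while distances are still measured in $G_{\cP}$. We write $n\coloneqq|V|$.

\subsection{Augmenting a partial transversal}
A pair $(X,Y)$ of vertex sets is \textbf{admissible} if $Y$ is a partial independent transversal, every vertex of $X$ has at least one neighbor in $Y$, and every vertex of $Y$ has at most one neighbor in $X$. Put $Y^*\coloneqq Y\cap N_G(X)$. Note that $X\cap Y=\emptyset$ and $|X|\le|Y^*|$. A vertex is \textbf{exceptional} if its block contains no vertex of $Y\setminus Y^*$ and it has no neighbor in $X\cup Y^*$.

The next lemma is a local version of Haxell's alternating-tree argument (see~\cite{Hax01,GH20}). Simulating bounded augmentations in a constant number of rounds is familiar from Nguyen--Onak~\cite{NO08}.

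\begin{lemma}\label{LEMMA:augment}
For every integer $d\ge1$ and every $\zeta>0$ there exists $D$ such that, for every $Q$, some local procedure does the following. Given a partitioned graph that is a $(d,D,Q)$-input, it outputs an admissible pair whose expected number of exceptional vertices is at most $\zeta n$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:augment}]
Let $L\coloneqq\lceil2/\zeta\rceil$, $D\coloneqq4L+4$ and $b\coloneqq(2d)^D$. For pairwise disjoint vertex sets $Y,X_1,\ldots,X_L$, write $X\coloneqq\bigcup_iX_i$ and $Y_i\coloneqq Y\cap N_G(X_i)$. Let $\cB_0$ be the family of blocks disjoint from $Y$, and for $i\in[L]$ let $\cB_i$ be the family of blocks meeting $Y_i$. We call $(Y,X_1,\ldots,X_L)$ a \textbf{configuration} if
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} $Y$ is a partial independent transversal and $X$ is independent in $G$;
\item\label{C2} every vertex of $Y$ has at most one neighbor in $X$;
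\item\label{C3} every vertex of $X_i$ lies in a block of $\cB_{i-1}$.
\end{enumerate}
By~\ref{C1} and~\ref{C2}, the families $\cB_0,\ldots,\cB_L$ are pairwise disjoint. The \textbf{signature} of a configuration is
\begin{align*}
(\sigma_0,\ldots,\sigma_{2L})\coloneqq(|Y|,|X_1|,-|Y_1|,\ldots,|X_L|,-|Y_L|).
\end{align*}

Let $i\in[L]$. A vertex $v$ in a block of $\cB_{i-1}$ is \textbf{exposed} if it has no neighbor in $\bigcup_{j\le i}(X_j\cup Y_j)$. Such a vertex is not in $Y$, since otherwise it would have a neighbor in $X_{i-1}$. If it is in $X$, then it is in $X_i$ by~\ref{C3}. The \textbf{move} at an exposed vertex $v$ is defined as follows.

\medskip
\textbf{Case 1}: $v\notin X$.

Delete from $X$ every vertex that is adjacent to $v$ or has a common neighbor with $v$ in $Y$, and add $v$ to $X_i$. Since $v$ is exposed, all deleted vertices come from sets $X_j$ with $j>i$.

\medskip
\textbf{Case 2}: $v\in X_i$.

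Here $v$ has no neighbor in $X$ by~\ref{C1}. It has none in $Y$ either, since such a neighbor would lie in $Y_i$. Transfer $v$ from $X_i$ to $Y$, and delete from $Y$ the previous vertex of its block, if there is one.

\medskip
In both cases, finish by going through $j=i,\ldots,L$ in order and deleting the vertices of $X_j$ that violate~\ref{C3}.

\begin{claim}\label{CLAIM:move}
A move at $v$ gives a configuration with lexicographically larger signature. It changes $Y,X_1,\ldots,X_L$ only within distance $2L$ of $v$, and it is determined by these sets within distance $2L+2$ of $v$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:move}]
Both cases preserve~\ref{C1} and~\ref{C2}. They do not change $\cB_0,\ldots,\cB_{i-2}$, so the final deletions restore~\ref{C3}. In Case~1, the first coordinate of the signature that changes is $|X_i|$, and it increases. In Case~2, the first one is $|Y|$ if $i=1$ and $-|Y_{i-1}|$ if $i\ge2$, and again it increases.

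Consider a vertex deleted from $X_j$ in the final step. Either it lies in the block of $v$, or the vertex of $Y$ in its block has a neighbor that was deleted from $X_{j-1}$. By induction on $j$, every vertex deleted from $X_j$ is within distance $2j$ of $v$. The last assertion follows, because exposure and condition~\ref{C3} at a vertex can be checked within distance $2$ of it.
\end{proof}

A move changes each coordinate of the signature by at most $b$. So it increases $\sum_{j}(b+1)^{2L-j}\sigma_j$ by at least $1$. Starting from the empty configuration, any sequence of moves therefore has length at most $Mn$, where $M\coloneqq(b+1)^{2L+1}$.

A \textbf{sweep} goes through the labels $q=1,\ldots,Q$ and, for each $q$, makes the moves at all currently exposed vertices with label $q$. These vertices are at distance more than $D$ from one another, so by Claim~\ref{CLAIM:move} their moves do not interfere. Let $e_t$ be the number of exposed vertices after $t$ sweeps from the empty configuration. If $v$ is exposed at the start of a sweep, then that sweep makes a move within distance $D$ of $v$. Indeed, either $v$ is still exposed when its label is reached, or a nearby move has changed its status. Hence $\sum_te_t\le bMn$.

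Let $T\coloneqq\lceil2(d+1)bM/\zeta\rceil$. The procedure has seed $(t,i)\in[T]\times[L]$. It runs $t$ sweeps and outputs $(X',Y)$, where $X'$ consists of the vertices of $X_1\cup\cdots\cup X_i$ that have a neighbor in $Y$. This pair is admissible, with $Y^*=Y_1\cup\cdots\cup Y_i$.

A vertex of $X$ with no neighbor in $Y$ is exposed. So every exceptional vertex lies in a block of $\cB_i$, or is exposed, or has an exposed neighbor. Averaging over the seed, we bound the expected number of exceptional vertices by $n/L+(d+1)bMn/T\le\zeta n$.
\end{proof}

\subsection{Proof of Proposition~\ref{PROP:good}~\ref{PROP:good-1}}
We combine Lemma~\ref{LEMMA:augment} with the weight-reduction argument of Aharoni--Berger--Ziv~\cite{ABZ07}, in the recursive form of Graf--Harris--Haxell~\cite{GHH22}. To keep the argument local, we stop each of its loops at a time chosen by the seed.

Fix $d$ and $W$. Let $N\coloneqq3W^2$, and take $D$ from Lemma~\ref{LEMMA:augment} with $\zeta\coloneqq1/(3N)$. Starting from $w_0\coloneqq w$, define integer weights $w_1,\ldots,w_N$ as follows. Let $T_s$ be the set of vertices whose weight $w_s$ is positive and is maximum in their block. Apply Lemma~\ref{LEMMA:augment}, with a fresh seed, to the subsystem on $T_s$. We obtain an admissible pair $(X_s,Y_s)$ whose set $Z_s\subseteq T_s$ of exceptional vertices satisfies $\E|Z_s|\le n/(3N)$. Put $F_s\coloneqq X_s\cup Y_s^*$ and
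\begin{align*}
w_{s+1}(v)\coloneqq\max\left\{0,\ w_s(v)-|N_G(v)\cap F_s|-\mathbf 1_{Z_s}(v)\right\}\quad\text{for }v\in V.
\end{align*}
Since $|F_s|\le2|Y_s^*|$ and $\Delta(G)\le d/2$, we have
\begin{align}\label{equ:loss}
w_s(V)-w_{s+1}(V)\le d|Y_s^*|+|Z_s|.
\end{align}

\begin{claim}\label{CLAIM:top}
If a block $B$ contains no vertex of $Y_s\setminus Y_s^*$, then $w_{s+1}(v)\le w_s(v)-1$ for all $v\in B\cap T_s$. Every $y\in Y_s^*$ has exactly one neighbor in $F_s$, satisfies $w_{s+1}(y)=w_s(y)-1$, and maximizes $w_{s+1}$ in its block.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:top}]
Each $v\in B\cap T_s$ has a neighbor in $F_s$ or lies in $Z_s$, which gives the first statement. A vertex $y\in Y_s^*$ has one neighbor in $X_s$ and none in $Y_s^*$. So $y\notin Z_s$, and its weight drops by exactly one. As the weights are integers, the first statement shows that $y$ still has maximum weight in its block.
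\end{proof}

Let $m_s$ be the number of blocks that meet $T_s$ but not $Y_s$. Each of them loses weight by Claim~\ref{CLAIM:top}, so $\sum_{s<N}m_s\le Wn$. As part of the seed, choose $\sigma\in\{0,\ldots,N-1\}$ uniformly, and put $I_\sigma\coloneqq Y_\sigma$. Blocks have size at most $d$, and $Y_\sigma$ consists of vertices of maximum weight in their blocks. Hence
\begin{align}\label{equ:bottom}
w_\sigma(I_\sigma)\ge\frac{w_\sigma(V)}d-Wm_\sigma,\qquad\text{where}\qquad\E[Wm_\sigma]\le\frac{W^2n}{N}=\frac n3.
\end{align}

For $s=\sigma-1,\ldots,0$, we turn $I_{s+1}$ into a partial independent transversal $I_s$. First delete the vertices $v$ with $w_{s+1}(v)=0$. Call $y\in Y_s^*$ \textbf{waiting} if it is not in the current set and has no neighbor in it. In one \textbf{round}, insert all waiting vertices, each replacing the current vertex of its block if there is one. The result is a partial independent transversal, because $Y_s^*$ is one.

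Let $I_s$ be the set after $u_s$ rounds, where $u_s\in[3N]$ is a further independent part of the seed. Let $g_s$ be the number of vertices then waiting. An inserted vertex is never removed in later rounds, so each vertex is waiting at the start of at most one round. Thus $\E\,g_s\le n/(3N)$, where we set $g_s\coloneqq0$ for $s\ge\sigma$.

\begin{claim}\label{CLAIM:gain}
For $s<\sigma$, we have $w_s(I_s)\ge w_{s+1}(I_{s+1})+|Y_s^*|-g_s$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:gain}]
By Claim~\ref{CLAIM:top}, no round decreases the weight $w_{s+1}$ of the current set. Every $v\in I_s$ has $w_{s+1}(v)>0$ or lies in $Y_s^*$, and in both cases $w_s(v)\ge w_{s+1}(v)+|N_G(v)\cap F_s|$. Therefore
\begin{align*}
w_s(I_s)\ge w_{s+1}(I_{s+1})+\sum_{v\in I_s}|N_G(v)\cap X_s|+\sum_{v\in I_s}|N_G(v)\cap Y_s^*|.
\end{align*}
Each $y\in Y_s^*\cap I_s$ contributes one to the first sum. Each $y\in Y_s^*$ with a neighbor in $I_s$ contributes at least one to the second. All other vertices of $Y_s^*$ are waiting.
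\end{proof}

Summing Claim~\ref{CLAIM:gain} over $s<\sigma$ and using~\eqref{equ:loss} and~\eqref{equ:bottom}, we get
\begin{align*}
\E\,w(I_0)\ge\frac{w(V)}d-\E[Wm_\sigma]-\sum_{s<N}\E|Z_s|-\sum_{s<N}\E\,g_s\ge\frac{w(V)}d-n.
\end{align*}
The set $I_0$ is built in boundedly many local steps, so the class is $1$-good. \qed

\subsection{Proof of Proposition~\ref{PROP:good}~\ref{PROP:good-2}}
The rounding below rests on the fact that a basic fractional matching has a vertex of small degree in its support (see~\cite{FKS93,CL12}). We reach a nearly basic solution by a local version of the random walks used in discrepancy theory~\cite{LM15}.

Let $c\coloneqq r-1+1/r$ and $D\coloneqq1$, and let $\eta\in(0,1)$ be small in terms of $r$ and $W$. Put
\begin{align*}
L\coloneqq\lceil rd/\eta^4\rceil,\qquad\kappa\coloneqq\eta2^{-L},\qquad N\coloneqq\lceil1/(\eta\kappa^2)\rceil,\qquad J\coloneqq\lceil1/\eta\rceil.
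\end{align*}
The input is an $r$-uniform multihypergraph of maximum degree at most $d$. Let $E$ be its edge set, let $n\coloneqq|E|$, and let $M$ be its vertex--edge incidence matrix.

Start with the vector $x^0\in\mathbb R^E$ whose entries are all $1/d$. Given $x^s$, let $M_s$ consist of the columns of $M$ with $x^s(e)\ge\eta$, and let $\nu_s\coloneqq\dim\ker M_s$. Take a vector $\xi^s$ of fresh private random signs on these edges, and put
\begin{align*}
z^s\coloneqq\left(\mathrm{Id}-\frac{M_s^{\top}M_s}{rd}\right)^L\xi^s\qquad\text{and}\qquad x^{s+1}\coloneqq x^s+\kappa z^s,
\end{align*}
where $z^s$ is extended by zero to $E$. This step is local.

The matrix $M_s^{\top}M_s$ is positive semidefinite, and its entries are nonnegative with row sums at most $rd$. So $|z^s(e)|\le2^L$, which keeps $x^{s+1}$ nonnegative, and all eigenvalues $\lambda$ of this matrix lie in $[0,rd]$. Conditionally on the past, $\E z^s=0$ and
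\begin{align*}
\E\|z^s\|^2=\sum_\lambda\left(1-\frac\lambda{rd}\right)^{2L}\ge\nu_s,\qquad
\E\|Mz^s\|^2=\sum_\lambda\lambda\left(1-\frac\lambda{rd}\right)^{2L}\le\frac{rdn}{2L}.
\end{align*}
Martingale increments are orthogonal and $N\kappa^2\le2/\eta$, so
\begin{align}\label{equ:loads}
\E\|M(x^s-x^0)\|^2\le\eta^3n\quad\text{for all }s\le N.
\end{align}
Also, $x^N$ is nonnegative and $\|Mx^0\|^2\le rn$, which gives
\begin{align*}
\kappa^2\sum_{s<N}\E\nu_s\le\E\|x^N\|^2\le\E\|Mx^N\|^2\le4rn.
\end{align*}
As part of the seed, choose $\sigma\in\{0,\ldots,N-1\}$ uniformly, and put $x\coloneqq x^\sigma$ and $\nu\coloneqq\nu_\sigma$. Then $\E x=x^0$ and $\E\nu\le4r\eta n$.

Discard the edges with $x(e)<\eta$, and all edges through a vertex $v$ with $(Mx)_v>1+\eta$. For such a vertex we have $(Mx)_v\le2\eta^{-2}(M(x-x^0))_v^2$, since $(Mx^0)_v\le1$. By~\eqref{equ:loads}, the expected total $x$-value of the discarded edges is at most $3\eta n$.

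Let $E'$ be any set of remaining edges. Call $e\in E'$ \textbf{light} in $E'$ if the edges of $E'$ that meet $e$, including $e$ itself, have total $x$-value at most $(1+\eta)c$.

\begin{claim}\label{CLAIM:light}
At least $\frac1r\left(\frac{|E'|}{r+1}-\nu\right)$ edges are light in $E'$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:light}]
The columns of $M$ indexed by $E'$ have rank at least $|E'|-\nu$, so $E'$ covers at least this many vertices. At most $r|E'|/(r+1)$ of them lie in more than $r$ edges of $E'$. Let $v$ be one of the others, and let $y\le1+\eta$ be the total $x$-value of the edges of $E'$ through $v$. One of these edges $e$ has $x(e)\ge y/r$. The edges of $E'$ meeting $e$ then have total value at most
\begin{align*}
y+(r-1)(1+\eta-x(e))\le\frac yr+(r-1)(1+\eta)\le(1+\eta)c.
\end{align*}
So $e$ is light. Each edge arises from at most $r$ vertices $v$.
\end{proof}

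For $J$ rounds, remove all edges that are light in the current set. Some round removes at most $\eta n$ edges, so by Claim~\ref{CLAIM:light} at most $(r+1)(\nu+r\eta n)$ edges survive. Discard the survivors too. Each has $x(e)\le2$, so the expected total $x$-value of all discarded edges is $O_r(\eta n)$.

Now process the removed edges in reverse order of rounds, and within a round in order of labels. Give each edge $e$ the first $\lfloor Jx(e)/((1+\eta)c)\rfloor$ elements of $[J]$ that have not been given to an edge meeting $e$. Enough elements are available, because $e$ was light when it was removed. As the last part of the seed, choose a uniform element of $[J]$, and output the set $I$ of edges that received it. This set is a matching, the whole procedure is local, and
\begin{align*}
\E\,w(I)\ge\frac{w(E)}{(1+\eta)cd}-O_r(\eta Wn)\ge\frac{w(E)}{cd}-n
\end{align*}
by the choice of $\eta$. So the class is $c$-good. \qed

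\section{Proof of Theorem~\ref{THM:perfect}}\label{SEC:perfect}
Here every color class must meet every block. We find almost all classes by random splitting, as in~\cite{Alo92}, and finish with the absorbing method of R\"odl--Ruci\'nski--Szemer\'edi~\cite{RRS06}.

Add isolated vertices so that every block has size exactly $k$. The number $n$ of vertices then satisfies $\log n\le2k^{1-\varepsilon}$. Put
\begin{align*}
\gamma\coloneqq\varepsilon/3,\qquad\ell\coloneqq\lceil\log k\rceil,\qquad d\coloneqq2\ell^2,\qquad s\coloneqq\lceil k/\ell^7\rceil.
\end{align*}
Our union bounds run over at most $nk$ events, each of probability $\exp(-k/\ell^{O(1)})$, so they succeed for large $k$.

\begin{lemma}\label{LEMMA:split}
Suppose that $U$ meets every block in exactly $m\ge s$ vertices and that $\Delta(G[U])\le(1/2-\gamma)m$. Let $q\coloneqq\lfloor m/d\rfloor$. Then there are a partition $U=U_0\cup\cdots\cup U_q$ and independently sampled independent transversals $I_i\subseteq U_i$, $i\in[q]$, such that
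\begin{enumerate}[label=(\roman*)]
\item each of $U_0,\ldots,U_q$ contains at most $d$ vertices of every block and at most $d/2$ neighbors of every vertex of $U$;
\item $\PP[u\in I_i]=1/d$ for all $i\in[q]$ and $u\in U_i$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:split}]
Independently for each block $B$, split $B\cap U$ uniformly at random into $q$ sets of size $d$, which go to $U_1,\ldots,U_q$, and a remainder, which goes to $U_0$. For $v\in U$, the quantity $|N_G(v)\cap U_i|$ is a sum of independent hypergeometric variables and has mean at most $(1/2-\gamma)d$. It exceeds $d/2$ with probability $e^{-\Omega(d)}=k^{-\omega(1)}$. Each such event depends on at most $k$ blocks, and each block affects at most $k^3$ events. So the Local Lemma gives a partition satisfying~(i). Fix it, and apply Theorem~\ref{THM:ABZ} to $G[U_i]$ for each $i\in[q]$.
\end{proof}

\begin{lemma}\label{LEMMA:almost}
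Suppose that $U$ meets every block in exactly $m\ge s$ vertices and that $\Delta(G[U])\le(1/2-2\gamma)m$. Then $U$ contains $m-s$ disjoint independent transversals whose removal from $G[U]$ leaves maximum degree at most $s$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:almost}]
We apply Lemma~\ref{LEMMA:split} repeatedly, writing $m$ and $\Delta$ for the current block size and maximum degree. If $m-q\le s$, then remove $m-s$ of the transversals and stop. The remaining degrees are at most $m/2\le m-q\le s$.

Otherwise remove all $q$ transversals. A vertex of current degree $g$ loses at least $g/d-1$ neighbors in expectation, and each transversal accounts for at most $d$ of them. By McDiarmid's inequality, a deviation of $m/(d\ell)$ has probability at most $2\exp(-2m/(d^3\ell^2))$. So there is an outcome in which the new parameters satisfy
\begin{align*}
\Delta'\le\left(1-\frac1d\right)\Delta+1+\frac m{d\ell}\qquad\text{and}\qquad\left(1-\frac1d\right)m\le m'\le\left(1-\frac1{2d}\right)m.
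\end{align*}
The ratio $\Delta/m$ grows by $O(1/(d\ell))$ in each step, and there are $O(d\log\ell)$ steps. Hence it stays below $1/2-\gamma$, and Lemma~\ref{LEMMA:split} applies throughout.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:perfect}]
Write $\Delta\coloneqq\Delta(G)\le(1/2-3\gamma)k$. Apply Lemma~\ref{LEMMA:split} to $V(G)$ to get $I_1,\ldots,I_q$, where $q=\lfloor k/d\rfloor$. Independently, \textbf{mark} each pair $(B,i)\in\cP\times[q]$ with probability $\ell^{-4}$. Let $A(B,i)$ be the set of vertices of $B$ that have no neighbor in $I_i$ and have at most $k/\ell^3$ neighbors in blocks $B'$ with $(B',i)$ marked.

\begin{claim}\label{CLAIM:holes}
With positive probability, every block $B$ has at least $s$ indices $i$ such that $(B,i)$ is marked and $|A(B,i)|\ge k/2$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:holes}]
For a given vertex, the expected number of $i$ such that it has a neighbor in $I_i$ is at most $\Delta/d$. By Markov's inequality, it fails the second condition for a given $i$ with probability at most $1/\ell$. So
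\begin{align*}
\sum_{i=1}^q\E|B\setminus A(B,i)|\le k\left(\frac\Delta d+\frac q\ell\right)\le\left(\frac12-2\gamma\right)kq.
\end{align*}
Markov's inequality now gives $\sum_i\PP[|A(B,i)|\ge k/2]\ge4\gamma q$. As $B$ is independent in $G$, the set $A(B,i)$ does not depend on the mark of $(B,i)$. The number of suitable indices is therefore a sum of independent Bernoulli variables, with mean at least $4\gamma q/\ell^4\ge2s$. The claim follows from Chernoff's inequality and a union bound.
\end{proof}

Fix such an outcome. For each block, choose exactly $s$ of these pairs and call them \textbf{holes}. For each hole $(B,i)$, delete from $I_i$ its vertex in $B$. The vertices outside the resulting sets $I_1',\ldots,I_q'$ meet every block in $k-q+s=(1-o(1))k$ vertices. Apply Lemma~\ref{LEMMA:split} to them to get $J_1,\ldots,J_{q'}$, and write $J_j(B)$ for the vertex of $J_j$ in $B$.

For a hole $(B,i)$ and a vertex $v\in B$, call $j$ \textbf{useful} if $J_j(B)\in A(B,i)$ and $v$ has no neighbor in $J_j$. The expected number of useful indices is at least
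\begin{align*}
\frac{k/2-q-d}{d}-\frac\Delta d\ge\frac{2\gamma k}d.
\end{align*}
By Chernoff's inequality and a union bound, we can fix $J_1,\ldots,J_{q'}$ so that every hole $(B,i)$ and every $v\in B$ have at least $\gamma k/d$ useful indices.

Each block now has $k-q-q'+s=(1-o(1))k$ unused vertices. Lemma~\ref{LEMMA:almost} gives $k-q-q'$ further disjoint independent transversals among them. The leftover set $Z$ has $s$ vertices in each block, and $\Delta(G[Z])\le s$. Choose a bijection $h\mapsto v_h$ from the holes to $Z$ such that $v_h\in B$ whenever $h=(B,i)$.

Define an auxiliary partitioned graph with one block for each hole $h$. This block consists of the pairs $(h,j)$ with $j$ useful for $h$ and $v_h$. For distinct holes $h=(B,i)$ and $h'=(B',i')$, join $(h,j)$ to $(h',j')$ if
\begin{enumerate}[label=(\alph*)]
\item $j=j'$ and $B=B'$, or
\item $j=j'$ and $v_h$ is adjacent to $v_{h'}$ in $G$, or
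\item $i=i'$ and $J_j(B)$ is adjacent to $J_{j'}(B')$ in $G$.
\end{enumerate}
A pair $(h,j)$ has at most $s$ neighbors of each of the types (a) and (b). It has at most $k/\ell^3$ of type (c), because $J_j(B)\in A(B,i)$ and all holes are marked. Since $2s+k/\ell^3\le\gamma k/(2d)$, Theorem~\ref{THM:Haxell} gives an independent transversal of the auxiliary graph.

For each of its members $(h,j)$, with $h=(B,i)$, transfer $J_j(B)$ to $I_i'$ and put $v_h$ into $J_j$. By (a), no vertex is transferred twice. By usefulness, a new member of a class has no neighbor among the old members. By (b) and (c), the new members of a class are pairwise nonadjacent. All holes are now filled and $Z$ is covered, so $V(G)$ is partitioned into $q+q'+(k-q-q')=k$ independent transversals.
\end{proof}

\section{Concluding remarks}\label{SEC:Remark}
The bound on the number of vertices in Theorem~\ref{THM:perfect} is used only in union bounds. In Theorem~\ref{THM:main} we could use the Local Lemma instead, because the color classes are produced locally. Those classes miss a small proportion of the blocks, and we do not know how to complete them while keeping the changes in every block small.

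\begin{problem}
Does Theorem~\ref{THM:perfect} hold with no restriction on the number of vertices?
\end{problem}

Our proof of Theorem~\ref{THM:main} shares the colors equally among the seeds, so it needs all vertices to use the same set of colors.

\begin{problem}
Is the list chromatic number of $G_{\cP}$ at most $(1+o(1))k$ whenever $(G,\cP)$ is $k$-bounded?
\end{problem}

\end{document}
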